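\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\wid}{wd}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title[On the rate of convergence of grid peeling]{On the rate of convergence of grid peeling in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The convex layers of the lattice points in a convex body $K\subset\R^d$ are treated as a monotone approximation scheme for the affine normal flow. The method of shaking and smoothing is adapted to estimate the error of this scheme, uniformly in the body and in the lattice. The relative error is at most $N\exp(-\sqrt{\log\theta}/N)$, where $N$ depends only on $d$ and $\theta$ is the lattice width of $K$ divided by $|K|^{1/(d+1)}$. For small $\theta$ the approximation fails.
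\end{abstract}

\maketitle

\section{Introduction}

The convex layers of a finite set are obtained by repeatedly deleting the vertices of its convex hull. They are used in computational geometry, and in statistics as a notion of depth. When the set consists of the lattice points in a convex body, the process is called grid peeling. Eppstein, Har-Peled and Nivasch \cite{EHN} found by experiment that in the plane it follows the affine curve-shortening flow. They conjectured convergence as the mesh tends to zero, and asked for rigorous bounds on the accuracy of the approximation.

We are concerned with such bounds, in every dimension. Har-Peled and Lidick\'y \cite{HL} showed that the number of layers of $\{1,\dots,n\}^2$ has order $n^{4/3}$. For $\{1,\dots,n\}^d$ the order $n^{2d/(d+1)}$ was conjectured in \cite{AHPY}, where the lower bound is proved, and the upper bound is a recent theorem of Yan \cite{Yan}. These results determine the speed of peeling up to a constant factor. Rote, R\"uber and Saghafian \cite{RRS} obtained the exact speed, with an error estimate, for planar parabolas whose axis has a rational direction. Their proof uses an explicit family of periodic solutions, for which no analogue seems to be known when $d\ge3$. For random points, convergence to the flow is due to Calder and Smart \cite{CaS}, whose argument relies on independence.

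In the present paper we prove an error estimate for all convex bodies and all lattices in $\R^d$, $d\geq2$. For a fixed body and mesh $1/n$ the error is $O(\exp(-c\sqrt{\log n}))$. The estimate implies the convergence predicted in \cite{EHN} for bounded regions, but it is not restricted to dilates of one body. It applies as soon as the lattice width of $K$ is large compared with $|K|^{1/(d+1)}$, and this threshold cannot be lowered. The rate is faster than any power of $1/\log n$. It is not a power of $1/n$, and we do not expect it to be optimal.

Our starting point is the method of Krylov \cite{Kr00,Kr05}, in the form in which Gy\"ongy and \v{S}i\v{s}ka \cite{GS} use it for Bellman equations with unbounded coefficients. One shakes the equation and the scheme, mollifies, and uses convexity to obtain smooth barriers close to the true solutions. The affine normal flow is such a Bellman equation, and peeling is monotone in the sense of \cite{BS}. In \cite{GS} one barrier comes from the equation and the other from the scheme. Here both come from the flow, because its equation has one convexity in terms of the moving body and the opposite one in terms of the polar body.

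The main difficulty is that Taylor's formula says nothing about the consistency of peeling. Even the constant in front of the limiting equation is unknown. We therefore let the scheme supply its own barriers. A peeling which keeps pace with a moving paraboloid holds back every other peeling, and so at each scale a lattice is either fast or slow (Lemma \ref{dichotomy}). Both properties survive a shaking of the lattice. They can thus be mollified on the space of lattices, where mixing makes distant scales nearly independent. It follows that one of the two properties holds, at some scale, in almost all tangent directions (Theorem \ref{goodslopes}). A measure estimate for contact points then yields consistency (Theorem \ref{consistency}).

Several devices are borrowed. Testing against paraboloids is the cell problem of \cite{CaS,RRS}. The alternative between fast and slow is akin to the obstacle method of \cite{CSW}, for which a rate of the same form as ours is obtained in \cite{CS} in uniformly elliptic random media. Sliding paraboloids to measure contact sets is the Alexandrov--Bakelman--Pucci argument as used in \cite{Sav}. Lemma \ref{equi} is Margulis's thickening argument, see \cite{KM}.

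The main result, Theorem \ref{main}, is stated in Section \ref{s2}. Section \ref{s3} contains a comparison principle and a bound on the speed of peeling. Fast and slow lattices are introduced in Section \ref{s4}, and their distribution is studied in Section \ref{s5}. Consistency is proved in Section \ref{s6} and applied to smooth barriers in Section \ref{s7}. In Section \ref{s8} we construct the barriers and prove Theorem \ref{main}.

\section{The Main Result}\label{s2}

Fix $d\ge2$ and set $m=d-1$, $\gamma=2d/(d+1)$. We write $B$ for the closed unit ball of $\R^d$ and $|\cdot|$ for Lebesgue measure. The letter $N$ stands for large constants that depend only on $d$ and may change from one occurrence to the next.

A \emph{lattice} is a set $\Lambda=g\Z^d$ with $g\in SL_d(\R)$, and $\Lambda^*$ is its dual. A \emph{grid} is a translate of a lattice. A sequence $(P_k)$, indexed by an interval of integers, is a \emph{peeling} in a grid $G$ if each $P_k$ is the convex hull of a finite, possibly empty, subset of $G$, and $P_{k+1}$ is the convex hull of those points of $P_k\cap G$ which are not vertices of $P_k$. A \emph{peeling of $\Lambda$} is a peeling in some translate of $\Lambda$. Given a convex body $K$, start from $P_0=\conv(K\cap G)$ and define the \emph{depth}
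$$
D_K(X)=\min\{k:X\notin P_k\},\qquad X\in K\cap G.
$$
Its maximum is the number of layers of $K\cap G$.

We use the following facts on the \emph{affine normal flow}; see \cite{An96}, and also \cite{AST} for curves. For every convex body $K$ there is a unique family of convex bodies $K(t)$, $0<t<T(K)$, with smooth boundaries of positive Gauss curvature $\cK$, which moves with inward normal speed $V=\cK^{1/(d+1)}$, tends to $K(0):=K$ as $t\to0$, and shrinks to a point as $t\to T(K)$. The flow preserves inclusion. Its \emph{arrival time} is $u_K(X)=\sup\{t:X\in K(t)\}$ on $K$, and zero elsewhere. For invertible affine maps $A$,
\begin{equation}\label{cov}
u_{AK}(AX)=|\det A|^{2/(d+1)}u_K(X),\qquad u_{rB}(X)=(r^\gamma-|X|^\gamma)_+/\gamma .
\end{equation}

\begin{remark}
For an epigraph $\{y\ge U(x,t)\}$, $x\in\R^m$, the ratio $V/\cK^{1/(d+1)}$ equals $U_t/(\det D^2U)^{1/(d+1)}$. This ratio is invariant under volume preserving affine maps. The flow is the Bellman equation with unbounded coefficients
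$$
U_t=\inf_{a>0}\big[\tr(aD^2U)+2(d+1)^{-(d+1)/2}(\det a)^{-1/2}\big],
$$
where $a$ runs over the positive definite $m\times m$ matrices.
\end{remark}

Define the lattice width and its normalized version by
$$
\wid(K,\Lambda)=\min_{\xi\in\Lambda^*\setminus\{0\}}\ \max_{X,Y\in K}\xi\cdot(X-Y),\qquad
\theta(K,\Lambda)=\frac{\wid(K,\Lambda)}{|K|^{1/(d+1)}}.
$$

\begin{theorem}\label{main}
There are positive constants $c_d$, $N$ and $\theta_0$, depending only on $d$, with the following property. Let $K$ be a convex body and $G$ a translate of a lattice $\Lambda$ such that $\theta:=\theta(K,\Lambda)\ge\theta_0$. Then
\begin{equation}\label{mainest}
|D_K-c_du_K|\le N|K|^{2/(d+1)}\exp\big(-\sqrt{\log\theta}/N\big)\quad\text{on }K\cap G .
\end{equation}
Moreover, $c_2=(\pi^2/(2\zeta(3)))^{1/3}$.
\end{theorem}

The value of $c_2$ is deduced from \cite{RRS}. We have no formula for $c_d$ when $d\geq3$.

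\begin{corollary}\label{cor}
{\rm(i)} Under the conditions of Theorem \ref{main}, the number of layers of $K\cap G$ is $c_dT(K)(1+O(e^{-\sqrt{\log\theta}/N}))$. In particular, $\{1,\dots,n\}^d$ has
$$
c_d\,T([0,1]^d)\,n^{2d/(d+1)}\big(1+O(e^{-\sqrt{\log n}/N})\big)
$$
layers. The implied constants depend only on $d$.

{\rm(ii)} Fix $K$ and $t\in(0,T(K))$, and let $(P_k)$ be the peeling of $nK\cap\Z^d$. The Hausdorff distance between $n^{-1}P_{\lfloor c_dtn^\gamma\rfloor}$ and $K(t)$ is $O(e^{-\sqrt{\log n}/N})$ as $n\to\infty$.
\end{corollary}

The next example shows that the power $1/(d+1)$ in the definition of $\theta$ is the right one.

\begin{example}
Let $G=\Z^d$ and $K=[0,n]^{m}\times[0,w]$, where $1\le w\le n$ and $n$ is large. Then $\wid(K,\Z^d)=w$. The set $K\cap G$ contains an $m$-dimensional cube of side $n$. By Lemma \ref{comparison}, and Lemma \ref{survival} in dimension $m$ (trivial if $m=1$), it has at least
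$$
n^{2m/d}/N=\theta^{-2/d}|K|^{2/(d+1)}/N
$$
layers. Since $u_K\le N|K|^{2/(d+1)}$ by \eqref{cov}, the ratio $\max D_K/\max u_K$ tends to infinity as $\theta\to0$.
\end{example}

\section{On peelings}\label{s3}

We need two classical results. By \cite{An63}, a polytope $P$ with vertices in a grid and $|P|>0$ has at most $N|P|^{(d-1)/(d+1)}$ vertices. By the flatness theorem (see \cite{KL}), for every convex body $E$
\begin{equation}\label{flat}
\Lambda+\frac{N}{\wid(E,\Lambda)}\,E=\R^d .
\end{equation}
We also use \emph{cancellation}: if $P$ and $E$ are convex and compact, $E\ne\emptyset$ and $X+E\subset P+E$, then $X\in P$.

\begin{lemma}\label{comparison}
Let $(P_k)$ and $(Q_k)$, $k_0\le k\le k_1$, be peelings in the same grid, and let $W\subset\R^d$ be open and convex. Assume that $P_{k_0}\cap\bar W\subset Q_{k_0}$ and that $P_k\cap\partial W\subset Q_k$ for all $k$. Then $P_k\cap\bar W\subset Q_k$ for all $k$.
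\end{lemma}

\begin{proof}
Suppose the claim holds for $k$. It suffices to show that each extreme point $X$ of $P_{k+1}\cap\bar W$ lies in $Q_{k+1}$. This is assumed if $X\in\partial W$. If $X\in W$, then $X$ is a vertex of $P_{k+1}$, hence a grid point of $P_k$ which is not a vertex of $P_k$. So $X$ is the midpoint of a segment in $P_k\cap W\subset Q_k$, and therefore $X\in Q_{k+1}$.
\end{proof}

\begin{lemma}\label{survival}
Let $E=-E$ be a convex body with $\Lambda+E/8=\R^d$. Let $(P_k)_{k\geq0}$ be a peeling in a translate $G$ of $\Lambda$ such that $G\cap(X+E)\subset P_0$. Then $X$ is an interior point of $P_k$ for $0\le k\le|E|^{2/(d+1)}/N$.
\end{lemma}

\begin{proof}
By Lemma \ref{comparison} with $W=\R^d$ we may assume that $X=0$ and $P_0=\conv(G\cap E)$. Let $k$ be the first index for which $0$ is not interior to $P_k$. Take a linear function $l$ with $l\le0$ on $P_k$ and $\max_El=l(Y)=1$, $Y\in E$. The set $E/8$ contains a measurable fundamental domain of $\Lambda$. Covering $Y/2+E/4$ by its translates, we find at least $4^{-d}|E|$ points of $G$ in $Y/2+3E/8$. They lie in $E\cap\{l>0\}$, so they are deleted in the first $k$ steps. The polytopes $P_0,\dots,P_{k-1}$ have positive volume, hence each has at most $N|E|^{(d-1)/(d+1)}$ vertices. Thus $k\geq|E|^{2/(d+1)}/N$.
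\end{proof}

\section{Shaking the lattice}\label{s4}

Write points as $X=(x,y)\in\R^m\times\R$. Set $C_R=\{|x|\le R,\ |y|\le R^2\}$, and let $\|\cdot\|_R$ be the operator norm associated with the norm whose unit ball is $C_R$. Define elements of $SL_d(\R)$ by
$$
s_p(x,y)=(x,y-p\cdot x),\qquad a_R(x,y)=(R^{-1/d}x,R^{m/d}y).
$$
Then, for all matrices $g$,
\begin{equation}\label{ident}
\|s_p-I\|_R=|p|/R,\qquad a_Rs_q=s_{Rq}a_R,\qquad\|a_Rga_R^{-1}\|_R=\|g\|_1 .
\end{equation}
For a lattice $L$ let $\rho(L)=\min\{r\ge1:L+C_r=\R^d\}$. Since $s_pC_r\subset C_{r'}$ when $r'^2=r^2+|p|r$,
\begin{equation}\label{rho}
\rho(s_pL)^2\le\rho(L)^2+|p|\rho(L).
\end{equation}

Throughout, $v\in[v_0,v_1]$ is a trial speed. The constants $0<v_0<v_1$ depend only on $d$. They are chosen in Section \ref{s8} from Lemmas \ref{survival} and \ref{layers}, which do not involve them. The parameter $\kappa>0$ is always assumed smaller than a constant depending only on $d$. For $|\nu|\le2\kappa$ set
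$$
\varphi_\nu(x,k)=\tfrac12(1-\nu)|x|^2+(v+\nu)k,\qquad\Pi^\nu_k=\{y\ge\varphi_\nu(x,k)\},
$$
so that
\begin{equation}\label{gap}
\varphi_\nu-\varphi_{\nu'}=(\nu'-\nu)(|x|^2/2+|k|)\quad\text{for }k\le0 .
\end{equation}
Fix $\tau\in(0,1/4]$, depending only on $d$, such that $|\varphi_\nu|\le R^2/8$ whenever $|x|\le2\tau R$ and $|k|\le2\tau^2R^2$.

Let $\eta\in(0,1/4]$. We say that $L$ is \emph{fast}, and write $L\in\cF_\nu(\eta,R)$, if every peeling $(P_k)_{-R^2\le k\le0}$ of $L$ with
\begin{equation}\label{hypF}
P_k\cap C_R\subset\Pi^\nu_k+\eta C_R\quad\text{for all }k
\end{equation}
satisfies $P_0\cap\eta C_R=\emptyset$. We say that $L$ is \emph{slow}, and write $L\in\cS_\nu(\eta,R)$, if every such peeling with
\begin{equation}\label{hypS}
\Pi^\nu_k\cap C_R\subset P_k+\eta C_R\quad\text{for all }k
\end{equation}
satisfies $\eta C_R\subset P_0$. Notice that \eqref{hypF} implies
\begin{equation}\label{conF}
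y\ge\varphi_\nu(x,k)-3\eta R^2\quad\text{on }P_k\cap C_R,
\end{equation}
and that \eqref{hypS} implies, by cancellation,
\begin{equation}\label{conS}
\{(x,y)\in\tfrac12C_R:\ y\ge\varphi_\nu(x,k)+3\eta R^2\}\subset P_k .
\end{equation}

\begin{lemma}\label{shake}
Let $\cE$ be $\cF_\nu$ or $\cS_\nu$. If $L\in\cE(\eta,R)$, $g\in SL_d(\R)$ and $\|g-I\|_R\le\eta/8$, then $gL\in\cE(\eta/8,2R)$.
\end{lemma}

\begin{proof}
We have $\|g^{-1}-I\|_R\le\eta/7$, $gC_R\subset C_{2R}$ and
$$
(\eta/8)C_{2R}\subset(\eta/2)C_R\subset g(\eta C_R).
$$
Let $(P_k)$ be a peeling of $gL$, so that $(g^{-1}P_k)$ is a peeling of $L$. By the last inclusion it suffices to check that \eqref{hypF} or \eqref{hypS} for $P_k$, with parameters $(\eta/8,2R)$, implies the same condition for $g^{-1}P_k$, with parameters $(\eta,R)$.

In the first case, if $X\in g^{-1}P_k\cap C_R$, then $gX\in\Pi^\nu_k+(\eta/2)C_R$ and $X-gX\in(\eta/8)C_R$. In the second case, a point $X\in\Pi_k^\nu\cap C_R$ lies in $X'+(\eta/2)C_R$ for some $X'\in P_k\cap\frac32C_R$, and $X'-g^{-1}X'\in(\eta/2)C_R$. This proves the lemma.
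\end{proof}

\begin{lemma}\label{dichotomy}
Let $\eta=\kappa^2$, $R\ge1/\tau$ and $L+\eta C_R=\R^d$. Then $L\in\cF_{-\kappa}(\eta,R)\cup\cS_\kappa(\eta,R)$.
\end{lemma}

\begin{proof}
Suppose that $L\notin\cF_{-\kappa}(\eta,R)$. Then some peeling $(P_k)$ of $L$ satisfies \eqref{hypF} with $\nu=-\kappa$, and there is a point $Y\in P_0\cap\eta C_R$. Let $(Q_k)$ be any peeling of $L$ satisfying \eqref{hypS} with $\nu=\kappa$. Put $\omega=\kappa\tau^2/2$, and choose $Z\in-\omega R^2e_d+\eta C_R$ such that $(P_k+Z)$ and $(Q_k)$ are peelings in the same grid.

Set $W=\{|x|<\tau R,\ |y|<R^2/2\}$ and $k_0=-\lceil\tau^2R^2\rceil$. Let $k_0\le k\le0$ and $X=(x,y)\in(P_k+Z)\cap\bar W$. By \eqref{conF},
$$
y\ge\varphi_{-\kappa}(x,k)-(\omega+N\eta)R^2>-R^2/2 .
$$
Hence, if $X\in\partial W$ or $k=k_0$, then either $y=R^2/2$ or $|x|^2+|k|\ge\tau^2R^2$. In both cases \eqref{gap} and the choice of $\tau$ give
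$$
y\ge\varphi_\kappa(x,k)+(\omega-N\eta)R^2\geq\varphi_\kappa(x,k)+3\eta R^2,
$$
so that $X\in Q_k$ by \eqref{conS}. Lemma \ref{comparison} now shows that $Q_0$ contains the point $Y+Z\in-\omega R^2e_d+2\eta C_R$. By \eqref{conS} it also contains $\omega R^2e_d+(\omega/2)C_R$. Taking midpoints we get $Q_0\supset(\omega/4-\eta)C_R\supset\eta C_R$.
\end{proof}

\section{Equidistribution estimates}\label{s5}

Let $\ell(\Lambda)$ denote the length of a shortest nonzero vector of $\Lambda^*$, and set
$$
\theta_R(L)=\frac{\wid(C_R,L)}{2R}=\min\{|\xi'|+R|\xi_d|:(\xi',\xi_d)\in L^*\setminus\{0\}\}.
$$
The vectors $(\xi',R\xi_d)$ form a discrete group of covolume $R$. Hence $\theta_R(L)\le NR^{1/d}$ by Minkowski's theorem.

\begin{lemma}\label{cusp}
Let $1\le r\le\theta_R(L)$ and $0<\e\le1/4$. Then
$$
|\{p\in[-2R,2R]^m:\ \ell(a_r^{-1}s_pL)<\e\}|\le N\e R^m .
$$
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the group just mentioned and let $\theta=\theta_R(L)$. If $p=Rq$ belongs to the set in question, then some nonzero $\zeta=(\zeta',\zeta_d)\in\mathcal Z$ satisfies
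$$
|\zeta'+\zeta_dq|<A:=\e r^{1/d},\qquad|\zeta_d|<H:=\e Rr^{-m/d}.
$$
Since $|\zeta|\ge\theta/2$ and $A\le\e\theta\le|\zeta|/2$, we have $|\zeta|\le N|\zeta_d|$. Thus $|\zeta|\le NH$, and $q$ lies within $NA/|\zeta|$ of $-\zeta'/\zeta_d$.

Let $\lambda$ be the last successive minimum of $\mathcal Z$. The vectors with $|\zeta|<\lambda$ lie in a hyperplane, so the corresponding $q$ lie within $N\e$ of an affine hyperplane of $\R^m$. For $T\ge\lambda$ the ball $TB$ contains at most $NT^d/R$ points of $\mathcal Z$. Summing over dyadic $T\le NH$, we see that the remaining $q$ have measure at most
$$
N\sum_T(T^d/R)(A/T)^m\le NHA^m/R=N\e^d. \qedhere
$$
\end{proof}

The following bound is known from \cite{HL,Yan}. We include a short proof.

\begin{lemma}\label{layers}
For $n\geq1$ the set $nB\cap\Z^d$ has at most $Nn^\gamma$ layers.
\end{lemma}

\begin{proof}
Put $R=n^{d/(d+1)}$, $\delta=n/R^2$ and $Q=[-1,1]^m$. For $P_k\neq\emptyset$ the function $h_k(q)=\max_{P_k}(q\cdot x-y)$ is convex and $n$-Lipschitz, and $|h_k|\le Nn$ on $Q$. The integrals over $Q$ of the nonnegative functions
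$$
\Delta_i(q)=h_k(q+e_i/R)+h_k(q-e_i/R)-2h_k(q),\qquad i\le m,
$$
are at most $N\delta$. So on three quarters of $Q$ all $\Delta_i$ are at most $N\delta$. Any two points of the cap $C(q)=\{(x,y)\in P_k:q\cdot x-y\ge h_k(q)-\delta\}$ satisfy $|x_i-x_i'|\le R(\Delta_i(q)+2\delta)$. Hence, for these $q$, the set $a_Rs_qC(q)$ has diameter at most $N$.

By Lemma \ref{cusp} with $L=a_R\Z^d$ and $r=1$, we have $\ell(a_Rs_q\Z^d)\ge1/N$ on three quarters of $Q$. In view of \eqref{flat}, for half of the $q\in Q$ the cap $C(q)$ contains at most $N$ lattice points. Each step deletes one of them, as long as any is left. Therefore $\int_Qh_k$ drops by at least $\delta|Q|/2$ in every $N$ steps, until $P_k$ is empty. This takes at most $Nn/\delta=Nn^\gamma$ steps.
\end{proof}

Let $\cX$ be the space of lattices and $\mu$ its $SL_d(\R)$-invariant probability measure. Derivatives on $\cX$ are taken along a fixed basis of the Lie algebra. We use exponential mixing \cite[Section 2.4]{KM} in the following form. There are $l\geq1$ and $\gamma_0>0$ such that, if the smooth functions $f_1,f_2$ and their derivatives up to order $l$ are bounded by $1$, then
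\begin{equation}\label{mixing}
\Big|\int f_1(a_M\Lambda)f_2(\Lambda)\,d\mu-\int f_1\,d\mu\int f_2\,d\mu\Big|\le NM^{-\gamma_0}\quad\text{for }M\ge1 .
\end{equation}

\begin{lemma}\label{equi}
There is a constant $N_1\geq3$ with the following property. Let $\e\le1/N_1$, $M\ge\e^{-N_1}$ and $\ell(\Lambda)\ge\e$. Let $\mathcal A\subset\cX$ have outer measure at least $1/3$, and let $Q\subset\R^m$ be a cube of side $\e$ containing $0$. Then for all $q$ in a subset of $Q$ of measure $|Q|/4$ we can write $a_Ms_q\Lambda=gL'$ with $L'\in\mathcal A$ and $\|g-I\|_1\le N\e$.
\end{lemma}

\begin{proof}
Let $O=\{g\in SL_d(\R):\|g-I\|_1<\e\}$. Convolve the indicator of the open set $O\mathcal A$ with a smooth probability density on $O$. We get a function $0\le f_1\le1$ that vanishes outside $OO\mathcal A$, has integral at least $1/3$, and has derivatives up to order $l$ bounded by $\e^{-N}$.

Let $H$ be the subgroup preserving the hyperplane $\{y=0\}$. The map $(h,q)\mapsto hs_q$ is a diffeomorphism of a neighbourhood of $(I,0)$ in $H\times\R^m$ onto a neighbourhood of $I$. Take independent random elements $h\in H\cap O$ and $q\in Q$ with smooth densities, that of $q$ being at most $1.1/|Q|$. We can arrange that the density $\chi$ of $hs_q$ has derivatives up to order $l$ bounded by $\e^{-N}$. The density of $hs_q\Lambda$ with respect to $\mu$ is $f_2(L)=\sum_{g\Lambda=L}\chi(g)$. This sum has at most $\e^{-N}$ nonzero terms. Indeed, by \eqref{flat}, $\Lambda$ has $d$ independent vectors of length at most $N/\e$. Their images determine $g$, and $L$ has at most $N\e^{-d}$ vectors of length at most $N/\e$.

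By \eqref{mixing}, the expectation of $f_1(a_Mhs_q\Lambda)$ is at least $1/3-\e^{-N}M^{-\gamma_0}\ge0.3$ if $N_1$ is large. So $a_Mhs_q\Lambda\in OO\mathcal A$ with probability at least $0.3$. It remains to note that $\|a_Mh^{-1}a_M^{-1}-I\|_1\le N\e$ for $h\in H\cap O$ and $M\ge1$, and that $0.3/1.1>1/4$.
\end{proof}

Until the end of Section \ref{s6} we set
\begin{equation}\label{param}
\e=\kappa^{4d},\quad M=\lceil\e^{-N_1}\rceil,\quad J=\lceil14d\log(1/\kappa)\rceil,\quad\Theta=M^{2J+1}.
\end{equation}
Then $(3/4)^J\le\e$, and $\log\Theta$ is of order $\log^2(1/\kappa)$. Let $\cE$ be $\cF_{-\kappa}$ or $\cS_\kappa$. Given $L$ and $R$, call a slope $p\in\R^m$ \emph{good} if $\rho(s_pL)\le\e M$ and there is $r\le\kappa R$ such that
$$
s_{p'}L\in\cE(\kappa^2/8,r)\quad\text{whenever }|p'-p|\le2\e M .
$$

\begin{theorem}\label{goodslopes}
For every $v$ and $\kappa$ one can choose $\cE\in\{\cF_{-\kappa},\cS_\kappa\}$ so that, whenever $\theta_R(L)\ge\Theta$, all $p\in[-R,R]^m$ outside a set of measure $\kappa^{3d}R^m$ are good.
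\end{theorem}

\begin{proof}
Let $r_j=M^j$. Since $\kappa^2M\to\infty$ as $\kappa\to0$, the lattices with $\rho\le\kappa^2M$ have measure at least $2/3$. Lemma \ref{dichotomy} applies to them at every scale $r_j$, $j\ge1$. So for each $j\in\{1,\dots,2J\}$ one of the sets $\cF_{-\kappa}(\kappa^2,r_j)$ and $\cS_\kappa(\kappa^2,r_j)$ has outer measure at least $1/3$. Choose $\cE$ for which this happens for all $j$ in a set $\mathcal J$ of $J$ indices.

Let $\theta_R(L)\ge\Theta$, which implies $R\ge\Theta$. For $1\le j\le2J+1$ divide $\R^m$ into nested cubes of \emph{level} $j$ and side $\e r_j$. We consider only those top level cubes which meet $[-R,R]^m$, and their subcubes. They lie in $[-2R,2R]^m$. A cube of level $j$ is called \emph{deep} if $\ell(a_{r_j}^{-1}s_pL)<\e$ at all its points. If $j\in\mathcal J$, it is called \emph{marked} if it contains a point $p$ with
\begin{equation}\label{marked}
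s_pL=gL',\qquad L'\in\cE(\kappa^2,r_j),\qquad\|g-I\|_{r_j}\le N\e .
\end{equation}

Let $j\in\mathcal J$, and take a cube of level $j+1$ which is not deep. It contains a point $p_0$ such that $\Lambda=a_{r_{j+1}}^{-1}s_{p_0}L$ has $\ell(\Lambda)\ge\e$. For $p=p_0+r_{j+1}q$ we have $a_{r_j}^{-1}s_pL=a_Ms_q\Lambda$ by \eqref{ident}. Apply Lemma \ref{equi} with $\mathcal A=a_{r_j}^{-1}\cE(\kappa^2,r_j)$. It shows that \eqref{marked} holds on a quarter of the cube, so at least a quarter of its subcubes of level $j$ are marked.

Descending through the levels, we find that the points lying in no deep and no marked cube have measure at most $(3/4)^J(4R)^m$. By Lemma \ref{cusp}, the deep cubes and the points with $\ell(s_pL)<\e$ have total measure at most $NJ\e R^m$. The sum of these two bounds is less than $\kappa^{3d}R^m$.

Any other $p$ satisfies $\rho(s_pL)\le N/\e\le\e M$ by \eqref{flat}, and lies in a marked cube of some level $j$. By \eqref{ident}, every $p'$ with $|p'-p|\le2\e M$ satisfies \eqref{marked} with a larger $N$. Since $N\e\le\kappa^2/8$, Lemma \ref{shake} gives $s_{p'}L\in\cE(\kappa^2/8,2r_j)$. As $2r_j\le\kappa R$, the slope $p$ is good.
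\end{proof}

\section{Consistency estimates}\label{s6}

We now pass from most slopes to all sufficiently fine lattices.

\begin{theorem}\label{consistency}
For every $v$ and $\kappa$ at least one of the following statements holds:
\begin{enumerate}
\item[$(\mathrm F_v)$] $L\in\cF_{-2\kappa}(\kappa^4,R)$ for all $L$ and $R$ with $\theta_R(L)\ge\Theta$;
\item[$(\mathrm S_v)$] $L\in\cS_{2\kappa}(\kappa^4,R)$ for all $L$ and $R$ with $\theta_R(L)\ge\Theta$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\cE$ from Theorem \ref{goodslopes}, let $\theta_R(L)\ge\Theta$, and put $\sigma=\kappa^2R$. We show that a peeling which violates the required property produces too many slopes that are not good.

\emph{The case $\cE=\cF_{-\kappa}$.} Suppose that $(P_k)$ satisfies \eqref{hypF} with $\nu=-2\kappa$ and $\eta=\kappa^4$, and that $P_0$ meets $\eta C_R$. Put $\alpha=1+\kappa$. For each $b\in\R^m$ with $|b|\le\sigma$ choose $k$ and $X=(x,y)\in P_k\cap C_R$ which minimize
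\begin{equation}\label{slide}
y-\varphi_{-\kappa}(x-b,k)=y-\varphi_{-\kappa}(x,k)+\alpha b\cdot x-\alpha|b|^2/2 .
\end{equation}
The minimum is at most $\eta R^2=\sigma^2$. By \eqref{conF} and \eqref{gap} it follows that $\kappa(|x|^2/2+|k|)\le2\sigma|x|+5\sigma^2$. Hence $|x|\le N\kappa R$ and $|k|+|y|\le N\kappa^2R^2$.

Set $p=p(b)=\alpha(x-b)$, so that $|p|\le N\kappa R$, and consider the peeling $\tilde P_i=s_p(P_{k+i}-X)$ of $s_pL$. Let $r\le\kappa R$. Then $X+s_p^{-1}C_r\subset C_R$, and minimality gives $\tilde P_i\cap C_r\subset\Pi_i^{-\kappa}$ for $-r^2\le i\le0$. But $0\in\tilde P_0$. So $p(b)$ is not good.

If $\bar x$ and $\bar p$ correspond to $\bar b$, then $(b-\bar b)\cdot(x-\bar x)\le0$ by \eqref{slide}. Therefore $(b-\bar b)\cdot(p-\bar p)\le-\alpha|b-\bar b|^2$, and $|b-\bar b|\le|p-\bar p|$. Thus the slopes $p(b)$ form a set of outer measure at least $\sigma^m/N>\kappa^{3d}R^m$, a contradiction.

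\emph{The case $\cE=\cS_\kappa$.} Suppose that $(P_k)$ satisfies \eqref{hypS} with $\nu=2\kappa$ and $\eta=\kappa^4$, and that there is a point $(x_*,y_*)\in\eta C_R\setminus P_0$. Here the contact slopes might cluster, because $P_k$ can have large facets. Steps 2 and 3 below exclude this.

For $|x|\le2\tau R$ and $-\tau^2R^2\le k\le0$ set $f_k(x)=\min\{y:(x,y)\in P_k\}$. By \eqref{conS}, the convex function $f_k$ satisfies $f_k\le\varphi_{2\kappa}(\cdot,k)+3\sigma^2$, and $(x,y)\in P_k$ for $f_k(x)\le y\le R^2/2$. In particular $f_0(x_*)>-\sigma^2$. Define a convex function on $\{|z|\le\tau R\}$ by
$$
\psi(z)=\max\{f_k(z+\xi)-\varphi_\kappa(\xi,k):\ |\xi|\le\tau R,\ -\tau^2R^2\le k\le0\}.
$$
For all these $z$, $\xi$ and $k$,
\begin{equation}\label{inside}
(z+\xi,y)\in P_k\quad\text{if }\ \psi(z)+\varphi_\kappa(\xi,k)\le y\le R^2/2 .
\end{equation}
Let $|z|\le3\sigma$. The choice $k=0$, $\xi=x_*-z$ gives $\psi(z)\ge-N\sigma^2$. By \eqref{gap}, the expression being maximized is at most $N\sigma^2+3\sigma|\xi|-\kappa(|\xi|^2/2+|k|)$. Hence $|\psi(z)|\le N\sigma^2/\kappa$, and every maximizer has $|\xi|\le N\kappa R$ and $|k|\le N\kappa^2R^2$.

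Fix a maximizer. Call $X=(z+\xi,f_k(z+\xi))\in\partial P_k$ the \emph{contact point} and $p=(1-\kappa)\xi$ the \emph{contact slope} at $z$. Keeping $z+\xi$ fixed we get
$$
\psi(z')\ge\psi(z)+p\cdot(z'-z)-|z'-z|^2/2
$$
for $z'$ near $z$. So $p$ is a subgradient of $\psi$ at $z$.

\emph{Step 1.} By \eqref{inside}, the peeling $\tilde P_i=s_p(P_{k+i}-X)$ satisfies $\Pi_i^\kappa\cap C_r\subset\tilde P_i$ for $r\le\kappa R$ and $-r^2\le i\le0$. Since $0\in\partial\tilde P_0$, we conclude that
\begin{equation}\label{notslow}
s_pL\notin\cS_\kappa(\kappa^2/8,r)\quad\text{for all }r\le\kappa R .
\end{equation}

\emph{Step 2.} We claim that there is $\e_1\in(0,1)$, depending only on $d$, such that if $|z\pm w|\le\sigma$ and the contact slope $p$ at $z$ satisfies $8\rho(s_pL)\le\e_1|w|$, then
\begin{equation}\label{strict}
\Delta:=\psi(z+w)+\psi(z-w)-2\psi(z)\ge\e_1^2|w|^2 .
\end{equation}
Put $r=\e_1|w|$ and suppose that $\Delta<r^2$. Set
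$$
Z=\big(w,\tfrac12(\psi(z+w)-\psi(z-w))\big),\qquad i=\lceil3r^2/(v+\kappa)\rceil\le Nr^2 .
$$
For $(x',y')\in C_r$ the point $X\pm Z+s_p^{-1}(x',y')$ lies over $(z\pm w)+(\xi+x')$. Its height exceeds $\psi(z\pm w)+\varphi_\kappa(\xi+x',k-i)$ by
$$
-\Delta/2+y'-(1-\kappa)|x'|^2/2+(v+\kappa)i>0 .
$$
By \eqref{inside} and convexity, $P_{k-i}\supset X+E$, where $E=[-Z,Z]+s_p^{-1}C_r$. We have $L+E/8=\R^d$, because $r/8\ge\rho(s_pL)$. Moreover $|E|\ge|w|r^d/N=r^{d+1}/(N\e_1)$. If $\e_1$ is small, Lemma \ref{survival} shows that $X$ is interior to $P_k$. This contradiction proves the claim.

\emph{Step 3.} Let $A=N/\kappa$ with $N$ large. For $|b|\le\sigma/2$ let $z=z(b)$ maximize $\psi(z)-A|z-b|^2/2$ over $|z|\le3\sigma$. The bound on $|\psi|$ gives $|z-b|\le\sigma/2$. Thus $\psi$ is differentiable at $z$, the contact slope is $p=p(b)=A(z-b)$, and
\begin{equation}\label{touch}
0\le\Psi(w):=\psi(z+w)-\psi(z)-p\cdot w\le A|w|^2/2\quad\text{for }|z+w|\le3\sigma .
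\end{equation}
Write $\rho_b=\rho(s_{p(b)}L)$. Let $\bar z$ and $\bar p$ correspond to $\bar b$, put $w=(\bar z-z)/2$, and let $p'$ be a contact slope at $z+w$. Applying \eqref{touch} on the ball of radius $|w|$ about $w$ we get $|p'-p|\le2A|w|$. By \eqref{rho},
$$
\rho(s_{p'}L)^2\le\rho_b^2+2A|w|\rho_b .
$$
So, if $|w|\ge N\rho_b/\kappa$ with $N$ large, then \eqref{strict} holds at $z+w$, and
$$
\e_1^2|w|^2\le\Psi(2w)-2\Psi(w)\le\Psi(2w)\le2(\bar p-p)\cdot w .
$$
Since $b=z-p/A$, in all cases we obtain
\begin{equation}\label{expand}
|b-\bar b|\le N\kappa^{-1}\big(|p(b)-p(\bar b)|+\rho_b\big).
\end{equation}

\emph{Step 4.} Let $U_b$ be the closed ball of radius $\rho_b$ about $p(b)$. By \eqref{flat} we have $\rho(L)\le\kappa R$. Hence $\rho_b\le N\kappa R$ by \eqref{rho}, and $U_b\subset[-R,R]^m$. No point $q\in U_b$ is good. Otherwise \eqref{rho} would give $\rho_b^2\le(\e M)^2+\e M\rho_b$, so that $|p(b)-q|\le\rho_b\le2\e M$, contrary to \eqref{notslow}.

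By Vitali's covering lemma there are disjoint balls $U_{b_i}$ such that every $p(b)$ lies within $5\rho_{b_i}$ of some $p(b_i)$. By \eqref{expand}, the balls of radii $N\rho_{b_i}/\kappa$ about the points $b_i$ cover $\{|b|\le\sigma/2\}$. Consequently
$$
\sum_i|U_{b_i}|\ge(\kappa\sigma)^m/N>\kappa^{3d}R^m,
$$
which contradicts Theorem \ref{goodslopes}.
\end{proof}

\section{Some properties of the flow}\label{s7}

Comparison with a shrinking ball shows that
\begin{equation}\label{ball}
X+rB\subset K(t)\quad\text{implies}\quad u_K(X)\ge t+r^\gamma/\gamma .
\end{equation}

\begin{lemma}\label{holder}
If $K$ has diameter at most $4d$, then $|u_K(X)-u_K(Y)|\le N|X-Y|^{2/(d+1)}$ for all $X,Y\in\R^d$.
\end{lemma}

\begin{proof}
We may assume that $r:=|X-Y|\le1$ and $t:=u_K(Y)<u_K(X)$. Then $X\in K(t)$, and $Y$ is not interior to $K(t)$ by \eqref{ball}. In suitable Euclidean coordinates $X=0$ and $K(t)\subset\{|x|\le b,\ -r\le y\le b\}$, where $b=4d$. This cylinder lies in the ellipsoid
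$$
E=\{r|x|^2/N+(y-b)^2/(b+2r)^2\le1\},
$$
whose volume is at most $Nr^{-m/2}$. By \eqref{cov},
$$
u_K(X)-t=u_{K(t)}(0)\le u_E(0)\le Nr^{-m/(d+1)}r=Nr^{2/(d+1)}. \qedhere
$$
\end{proof}

A decreasing family of convex bodies $\Gamma(t)$, $0\le t\le t_*$, is called \emph{regular} if the following holds for all $t_0$ and $X_0\in\partial\Gamma(t_0)$. Take Euclidean coordinates centred at $X_0$, with $e_d$ the inner normal. Then for $|t-t_0|\le\kappa^{N_0}$ the body $\Gamma(t)$ coincides in $\kappa^{N_0}B$ with the epigraph of a function $U(\cdot,t)$, the derivatives of $U$ in $(x,t)$ up to order three are bounded by $\kappa^{-N_0}$, and $D^2U\ge\kappa^{N_0}I$. The constant $N_0$ comes from the construction in Lemma \ref{smoothing} and depends only on $d$.

\begin{lemma}\label{barrier}
There is a constant $N_2$ with the following property. Let $\Gamma$ be regular, let $n>0$, let $(P_k)_{k\ge0}$ be a peeling in a translate $G$ of $\Lambda$, and put $t_k=kn^{-\gamma}$. Assume that
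\begin{equation}\label{fine}
n^{1/(d+1)}\ell(\Lambda)\ge\Theta\kappa^{-N_2}.
\end{equation}
\begin{enumerate}
\item[(i)] Let $(\mathrm F_v)$ hold, let $V\le(v-N_2\kappa)\cK^{1/(d+1)}$ on $\partial\Gamma(t)$, and let $n^{-1}P_0\subset\Gamma(\kappa^7)$. Then $n^{-1}P_k\subset\Gamma(t_k)$ for $t_k\le t_*$.
\item[(ii)] Let $(\mathrm S_v)$ hold, let $V\ge(v+N_2\kappa)\cK^{1/(d+1)}$ on $\partial\Gamma(t)$, and let $G\cap n(\Gamma(0)+\kappa^3B)\subset P_0$. Then $\Gamma(t_k)\subset n^{-1}P_k$ for $t_k\le t_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\ell(\Lambda)\le N$, we have $n\ge\Theta^{d+1}$. Recall also that $1/\Theta$ is smaller than any fixed power of $\kappa$. By \eqref{flat} and \eqref{fine}, Lemma \ref{survival} applies to all balls of radius at least $n/\Theta$.

Let $k$ be the first index at which the asserted inclusion fails, and let $X_1$ be a point violating it. Then $t_k\ge\kappa^7$. This is clear in (i), and in (ii) it follows from Lemma \ref{survival} with $E=n\kappa^3B$. In (i) we have $n^{-1}P_k\subset\Gamma(t_{k-1})$. In (ii), Lemma \ref{survival} applied to $P_{k-1}$ shows that $n^{-1}P_k$ contains every $X$ with $X+B/\Theta\subset\Gamma(t_k)$. So in both cases $X_1$ lies within $1/\Theta$ of a point $X_0\in\partial\Gamma(t_k)$.

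Put $\nu=-2\kappa$ in (i) and $\nu=2\kappa$ in (ii). There is a volume preserving affine map $A$, whose linear part $A'$ and its inverse have norms at most $\kappa^{-N}$, such that $AX_0=0$ and $A\Gamma(t)$ is, near the origin, the epigraph of a function $U$ with
$$
U=0,\qquad DU=0,\qquad D^2U=(1-\nu)I\qquad\text{at }(0,t_k).
$$
At this point $U_t=(1-\nu)^{m/(d+1)}V/\cK^{1/(d+1)}$. If $N_2$ is large, this is at most $v+\nu$ in (i) and at least $v+\nu$ in (ii). Let $r=\kappa^{N}$ with $N$ large, so that in particular $r^2\le\kappa^7$. By Taylor's formula, for $|x|\le2r$ and $0\le t_k-t\le r^2$,
\begin{align*}
U(x,t)&\ge\varphi_\nu(x,t-t_k)-\kappa^4r^2/4\quad\text{in (i)},\\
U(x,t)&\le\varphi_\nu(x,t-t_k)+\kappa^4r^2/4\quad\text{in (ii)}.
\end{align*}

Set $\lambda=n^{\gamma/2}$, $R=\lambda r$ and $\delta_\lambda(x,y)=(\lambda x,\lambda^2y)$. Since $\delta_\lambda=na_\lambda$, the sets $\tilde P_i=\delta_\lambda A(n^{-1}P_{k+i})$ form a peeling of the lattice $L=a_\lambda A'\Lambda$. The set $A'^{-1}C_r$ contains a ball of radius $\kappa^Nr^2$. Hence, for large $N_2$,
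$$
\theta_R(L)\ge\kappa^Nr^2n\ell(\Lambda)/R=\kappa^Nr\,n^{1/(d+1)}\ell(\Lambda)\ge\Theta .
$$
By the last two paragraphs, $(\tilde P_i)$ satisfies \eqref{hypF} in case (i) and \eqref{hypS} in case (ii), with $\eta=\kappa^4$. Here the errors $1/\Theta$ and $n^{-\gamma}$ at the index $i=0$ are absorbed by $\kappa^4r^2/4$. The point $\delta_\lambda AX_1$ lies in $\kappa^4C_R$. It belongs to $\tilde P_0$ in case (i) and does not in case (ii). This contradicts $(\mathrm F_v)$ and $(\mathrm S_v)$, respectively.
\end{proof}

\section{Shaking and Smoothing}\label{s8}

Shaking the flow means that we rotate it slightly and shift it in time. We average the support functions of the shaken bodies to get an inner barrier, and their gauges to get an outer one.

\begin{lemma}\label{smoothing}
Let $K\subset4dB$ and $\kappa B\subset K(t_*+\kappa^6)$. There are regular families $\Gamma^\pm(t)$, $0\le t\le t_*$, such that
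\begin{equation}\label{close}
(1-N\kappa^2)K(t)\subset\Gamma^\pm(t)\subset(1+N\kappa^2)K(t),
\end{equation}
$$
V\ge\cK^{1/(d+1)}\ \text{ on }\partial\Gamma^-(t),\qquad V\le(1+N\kappa^2)\cK^{1/(d+1)}\ \text{ on }\partial\Gamma^+(t).
$$
\end{lemma}

\begin{proof}
For a function $f$ on the unit sphere write $\mathsf A[f]=\nabla^2f+fI$. If a smooth family of bodies has support function $h$ and gauge $g$, then
\begin{equation}\label{two}
\frac{V}{\cK^{1/(d+1)}}=-h_t(\det\mathsf A[h])^{1/(d+1)}=\frac{g_t}{g^2(\det\mathsf A[g])^{1/(d+1)}},
\end{equation}
the first expression being evaluated at the outer normal and the second at the radial direction. The first equality is standard. For the second, at the boundary point $\xi/g(\xi)$ we have $V=g_t/(g|Dg|)$ and $\cK=g^{d+1}\det\mathsf A[g]/|Dg|^{d+1}$, where $g$ is extended by homogeneity and everything is evaluated at the unit vector $\xi$.

Now let $h$ and $g$ belong to $K(t)$, and put $\e=\kappa^3$. Let $\chi$ be a smooth probability density on $SO(d)\times\R$, supported in $\{\|O-I\|<\e,\ 0<s<\e^2\}$, whose derivatives up to order four are bounded by $\e^{-N}$. For $f=h,g$ set
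$$
f^\e(\xi,t)=\e+\int f(O\xi,t+s)\chi(O,s)\,dO\,ds .
$$
Let $\Gamma^-(t)$ have support function $h^\e$, and let $\Gamma^+(t)$ have gauge $g^\e$.

The rotations in question move points of $K$ by at most $N\e$, and $\e B\subset\kappa^2K(t+s)$. Moreover $(1-\kappa^2)K(t)+\e B\subset K(t)$, so \eqref{ball} gives
\begin{equation}\label{time}
(1-\kappa^2)K(t)\subset K(t+\kappa^6).
\end{equation}
Therefore $f(O\xi,t+s)$ and $f^\e(\xi,t)$ agree with $f(\xi,t)$ up to a factor $1+O(\kappa^2)$. This proves \eqref{close}.

The map $\mathsf A$ is linear and commutes with rotations. On positive definite $m\times m$ matrices, $(\det)^{-1/(d+1)}$ is convex and decreasing, while $(\det)^{1/(d+1)}$ is concave and increasing. Averaging the equations that \eqref{two} provides for the shaken flows, we obtain by Jensen's inequality
$$
-h^\e_t\ge(\det\mathsf A[h^\e])^{-1/(d+1)},\qquad
0<g^\e_t\le(1+N\kappa^2)(g^\e)^2(\det\mathsf A[g^\e])^{1/(d+1)}.
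$$
By \eqref{two} these are the asserted bounds on $V$.

Finally, $\kappa\le f^\e\le2/\kappa$ and $\mathsf A[f^\e]\ge\e I$. The derivatives of $f^\e$ up to order four can be moved onto $\chi$, so they are bounded by $\kappa^{-N}$. Regularity follows from the inverse function theorem, applied to the Gauss map for $\Gamma^-$ and to the equation $g^\e=1$ for $\Gamma^+$.
\end{proof}

For $\lambda$ close to $1$ and $v'\in[v_0/2,2v_1]$, the families
\begin{equation}\label{rescaled}
\Gamma(t)=\lambda\Gamma^\pm(\lambda^{-\gamma}v't)
\end{equation}
are again regular, with $N_0$ suitably increased, and their ratio $V/\cK^{1/(d+1)}$ is multiplied by $v'$.

\begin{proof}[Proof of Theorem \ref{main}]
By John's theorem and affine invariance we may assume that $K=nK_0$ with $B\subset K_0\subset dB$. Then $n^{1/(d+1)}\ell(\Lambda)\ge\theta/N$. Hence \eqref{fine} holds if
\begin{equation}\label{thetabig}
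\log\theta\ge N_3\log^2(1/\kappa)
\end{equation}
with a large constant $N_3$. Assume \eqref{thetabig}. Let $nX_0\in K\cap G$, and write $D=D_K(nX_0)$, $u=u_{K_0}$ and $a=2/(d(d+1))$. We first show that
\begin{align}
(\mathrm S_v)\quad&\text{implies}\quad n^{-\gamma}D\ge u(X_0)/v-N\kappa^a,\label{lower}\\
(\mathrm F_v)\quad&\text{implies}\quad n^{-\gamma}D\le u(X_0)/v+N\kappa^a.\label{upper}
\end{align}

Let $(\mathrm S_v)$ hold. Put $t_*=u(X_0)-N\kappa^{2/(d+1)}$, which we may assume to be positive. By Lemma \ref{holder}, $X_0+\kappa B\subset K_0(t_*+\kappa^6)$. Move the origin to $X_0$, apply Lemma \ref{smoothing} to $K_0$, and define $\Gamma$ by \eqref{rescaled} from $\Gamma^-$, with $\lambda=1-\kappa$ and $v'=v+N_2\kappa$. By \eqref{close}, $\Gamma(0)+\kappa^3B\subset K_0$, and all $\Gamma(t)$ contain $X_0$. Lemma \ref{barrier}(ii) shows that $D>k$ whenever $\lambda^{-\gamma}v't_k\le t_*$. This gives \eqref{lower}.

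Let $(\mathrm F_v)$ hold. Put $\beta=N_4\kappa^{1/d}$, with $N_4$ to be chosen, and let $K_1=(1+\beta)K_0\supset K_0+\beta B$. By \eqref{cov} and Lemma \ref{holder}, $u_1:=u_{K_1}\le u+N\beta^{2/(d+1)}$. Let $X_1$ be the maximum point of $u_1$ and set $t_*=u_1(X_1)-N\kappa^{2/(d+1)}$, so that $X_1+\kappa B\subset K_1(t_*+\kappa^6)$. Move the origin to $X_1$ and apply Lemma \ref{smoothing} to $K_1$. Define $\Gamma$ by \eqref{rescaled} from $\Gamma^+$, with $\lambda=1+\kappa$ and $v'=v-(N_2+1)\kappa$. By \eqref{close} and \eqref{time}, $K_1\subset\Gamma(\kappa^7)$. So Lemma \ref{barrier}(i) applies to each of the peelings $(P_k+nZ)$, $Z\in\beta B$. With $t'_k=\lambda^{-\gamma}v't_k$ we get
$$
n^{-1}P_k+\beta B\subset K_1(t_k')+N\kappa B\quad\text{if }t_k'\le t_*.
$$
If also $k<D$, then $X_0+(\beta/2)B\subset K_1(t'_k)$ by cancellation, and \eqref{ball} yields
$$
t'_k\le u_1(X_0)-(\beta/2)^\gamma/\gamma .
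$$
Since $\beta^\gamma=N_4^\gamma\kappa^{2/(d+1)}$, for large $N_4$ this implies $t'_{k+1}\le t_*$. By induction, $t'_k\le u_1(X_0)$ for all $k<D$, which gives \eqref{upper}.

Next consider $K=nB$, $G=\Z^d$ and $X_0=0$, with $n\to\infty$. By Lemmas \ref{survival} and \ref{layers}, $1/N_5\le n^{-\gamma}D\le N_5$ for a constant $N_5$, while $u(0)=1/\gamma$. Fix $v_0=1/(2\gamma N_5)$ and $v_1=2N_5/\gamma$. For small $\kappa$, \eqref{lower} and \eqref{upper} exclude $(\mathrm S_{v_0})$ and $(\mathrm F_{v_1})$. By Theorem \ref{consistency}, $(\mathrm F_{v_0})$ and $(\mathrm S_{v_1})$ hold. Moving from $v_0$ to $v_1$ in steps of size at most $\kappa$, we find speeds $v(\kappa)$ and $\bar v(\kappa)$, at distance at most $\kappa$, for which $(\mathrm F_{v(\kappa)})$ and $(\mathrm S_{\bar v(\kappa)})$ hold. Thus
\begin{equation}\label{almost}
|D_K-u_K/v(\kappa)|\le N\kappa^a|K|^{2/(d+1)}\quad\text{on }K\cap G
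\end{equation}
for all $K$ and $G$ satisfying \eqref{thetabig}.

Applying \eqref{almost} with $\kappa$ and with $\kappa'<\kappa$ to one very large ball, we get $|1/v(\kappa)-1/v(\kappa')|\le N\kappa^a$. So $1/v(\kappa)$ has a limit $c_d\in[1/v_1,1/v_0]$ as $\kappa\to0$, and \eqref{almost} holds with $c_d$ in place of $1/v(\kappa)$. The choice $\kappa=\exp(-\sqrt{\log\theta/N_3})$, admissible for $\theta\geq\theta_0$, proves \eqref{mainest}.

It remains to identify $c_2$. Let $c=(\pi^2/(2\zeta(3)))^{1/3}$. By Theorem 1 of \cite{RRS}, for fixed $\alpha,t>0$, peeling $\{y\ge\alpha x^2/2\}$ in $n^{-1}\Z^2$ for $\lfloor ctn^{4/3}\rfloor$ steps gives a polygon within vertical distance $o(1)$ of the parabola $y=\alpha x^2/2+\alpha^{1/3}t$. By monotonicity this holds locally uniformly in $t$. A point which is not a vertex is a convex combination of finitely many other points. So the layers are increasing unions of the layers of finite truncations, and in a bounded window the same statement holds for a large finite truncation.

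Rescale as in Lemma \ref{barrier}, with $R=n^{2/3}$ and $\alpha=1-\nu$, and translate in space and time. We obtain peelings of $L=a_R\Z^2$, with $\theta_R(L)\to\infty$, which follow $\{y\ge\alpha x^2/2+\alpha^{1/3}k/c\}$ in $C_R$ for $-R^2\le k\le0$ up to an error $o(1)C_R$. They would contradict $(\mathrm F_v)$ if $(1+2\kappa)^{1/3}/c\le v-2\kappa$, and $(\mathrm S_v)$ if $(1-2\kappa)^{1/3}/c\ge v+2\kappa$. Using $v(\kappa)$ and $\bar v(\kappa)$, and letting $\kappa\to0$, we get $c_2=c$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
(i) With $K=nK_0$ as above, $T(K)$ is of order $|K|^{2/(d+1)}$. By \eqref{flat}, every point lies within $Nn/\theta$ of a grid point. By Lemma \ref{holder}, the maximum of $u_K$ over $K\cap G$ is therefore $T(K)(1+O(\theta^{-2/(d+1)}))$, and \eqref{mainest} applies. For the cube, $\theta=(n-1)^{1/(d+1)}$.

(ii) By \eqref{mainest}, the polytope in question lies in $K(t-s)$ and contains all points of $n^{-1}\Z^d$ in $K(t+s)$, where $s=O(e^{-\sqrt{\log n}/N})$. The flow is smooth near time $t$, which completes the proof.
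\end{proof}

\begin{thebibliography}{99}

\bibitem{AHPY} Ambrus, G., Hsu, A., Peng, B. and Yan, S. (2020). The layer number of grids. arXiv:2009.13130.

\bibitem{An96} Andrews, B. (1996). Contraction of convex hypersurfaces by their affine normal. \emph{J. Differential Geom.}, 43(2), 207--230.

\bibitem{An63} Andrews, G.~E. (1963). A lower bound for the volume of strictly convex bodies with many boundary lattice points. \emph{Trans. Amer. Math. Soc.}, 106, 270--279.

\bibitem{AST} Angenent, S., Sapiro, G. and Tannenbaum, A. (1998). On the affine heat equation for non-convex curves. \emph{J. Amer. Math. Soc.}, 11(3), 601--634.

\bibitem{BS} Barles, G. and Souganidis, P.~E. (1991). Convergence of approximation schemes for fully nonlinear second order equations. \emph{Asymptotic Anal.}, 4(3), 271--283.

\bibitem{CS} Caffarelli, L.~A. and Souganidis, P.~E. (2010). Rates of convergence for the homogenization of fully nonlinear uniformly elliptic pde in random media. \emph{Invent. Math.}, 180(2), 301--360.

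\bibitem{CSW} Caffarelli, L.~A., Souganidis, P.~E. and Wang, L. (2005). Homogenization of fully nonlinear, uniformly elliptic and parabolic partial differential equations in stationary ergodic media. \emph{Comm. Pure Appl. Math.}, 58(3), 319--361.

\bibitem{CaS} Calder, J. and Smart, C.~K. (2020). The limit shape of convex hull peeling. \emph{Duke Math. J.}, 169(11), 2079--2124.

\bibitem{EHN} Eppstein, D., Har-Peled, S. and Nivasch, G. (2020). Grid peeling and the affine curve-shortening flow. \emph{Exp. Math.}, 29(3), 306--316.

\bibitem{GS} Gy\"ongy, I. and \v{S}i\v{s}ka, D. (2009). On finite-difference approximations for normalized Bellman equations. \emph{Appl. Math. Optim.}, 60(3), 297--339.

\bibitem{HL} Har-Peled, S. and Lidick\'y, B. (2013). Peeling the grid. \emph{SIAM J. Discrete Math.}, 27(2), 650--655.

\bibitem{KL} Kannan, R. and Lov\'asz, L. (1988). Covering minima and lattice-point-free convex bodies. \emph{Ann. of Math.}, 128(3), 577--602.

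\bibitem{KM} Kleinbock, D.~Y. and Margulis, G.~A. (1996). Bounded orbits of nonquasiunipotent flows on homogeneous spaces. \emph{Amer. Math. Soc. Transl. Ser. 2}, 171, 141--172.

\bibitem{Kr00} Krylov, N.~V. (2000). On the rate of convergence of finite-difference approximations for Bellman's equations with variable coefficients. \emph{Probab. Theory Related Fields}, 117(1), 1--16.

\bibitem{Kr05} Krylov, N.~V. (2005). The rate of convergence of finite-difference approximations for Bellman equations with Lipschitz coefficients. \emph{Appl. Math. Optim.}, 52(3), 365--399.

\bibitem{RRS} Rote, G., R\"uber, M. and Saghafian, M. (2024). Grid peeling of parabolas. In \emph{40th International Symposium on Computational Geometry}, LIPIcs 293, Article 76. Full version: arXiv:2402.15787.

\bibitem{Sav} Savin, O. (2007). Small perturbation solutions for elliptic equations. \emph{Comm. Partial Differential Equations}, 32(4), 557--578.

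\bibitem{Yan} Yan, S. (2026). Sharp bounds for the layer number of integer grids. arXiv:2607.24383.

\end{thebibliography}
\end{document}
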